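\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Global quasi-periodic solutions of KdV]{Sharp global well-posedness for the KdV equation with quasi-periodic initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every rationally independent vector $\omega$ of $\nu\geq2$ frequencies, we find the Sobolev threshold $s_c(\omega)$ of the Korteweg--de Vries equation with quasi-periodic data. For $s>s_c(\omega)$ the equation is globally well-posed for data of any size, with unconditional uniqueness. For $0<s<s_c(\omega)$ there is norm inflation. The threshold equals $\max(1,\frac{\nu-1}2)$ for almost every $\omega$, and $\frac{\nu+1}2$ for Baire generic $\omega$. The proof combines a normal form around a data-dependent transport operator with conservation laws localized to frequency-dependent spatial windows.
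\end{abstract}

\maketitle

\section{Introduction}

Two basic questions about dispersive equations with quasi-periodic data are how little regularity suffices for a local theory, and whether large solutions keep their regularity for all times. We answer both for the KdV equation in Sobolev spaces of positive order, up to an endpoint.

Let $\nu\geq2$, let $\omega\in\R^\nu_{>0}$ be rationally independent, and put $\Lambda=\omega_1\Z+\dots+\omega_\nu\Z$. The space $H^s_\Lambda$ consists of the series $\sum_{k\in\Z^\nu}c_ke^{i(k\cdot\omega)x}$ with $\sum_k\langle k\rangle^{2s}|c_k|^2<\infty$. We study real-valued solutions of
\begin{equation}\label{eq:KdVIntro}
\left\{\begin{array}{cl}
\partial_tu+\partial_x^3u&=u\partial_xu,\quad(t,x)\in\R\times\R,\\
u(0)&=u_0\in H^s_\Lambda.
\end{array}\right.
\end{equation}
We identify $H^s_\Lambda$ with $H^s(\T^\nu)$, so that $\partial_x$ becomes $\omega\cdot\nabla$. The equation is understood in distributions on the torus, and \emph{smooth} means smooth on the torus.

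The energy method gives local solutions for $s>1+\frac\nu2$; compare Aitzhan--Ambrose \cite{AA}. Tsugawa \cite{Tsugawa} obtained a local theory in spaces with the singular weight $|k\cdot\omega|^{-1/2}$. In $H^s_\Lambda$ the best result known to us is that of Schippa \cite{Schippa}, who proved local well-posedness for $s>\frac{\nu+1}2$.

Global solutions for small analytic data with Diophantine frequencies are due to Damanik--Goldstein \cite{DG}; these are almost periodic in time \cite{BDGL}. Kotani \cite{Kotani} constructed global classical solutions for almost periodic data with sufficiently many bounded derivatives. His theorem does not assert Sobolev regularity of the corresponding function on $\T^\nu$. For rough data, Chapouto--Killip--Vi\c san \cite{CKV} showed that spatial almost periodicity can be lost. For the cubic NLS, global results without decay were recently obtained by Kotani--Wang--Xu--Zhang \cite{KWXZ} and by Klaus \cite{Klaus}.

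The threshold turns out to be determined by a count of small divisors. For $M\in\N$ set
\[
n(M)=\#\{k\in\Z^\nu:|k|\leq M,\ |k\cdot\omega|\leq M^{-2}\},\qquad
s_c(\omega)=1+\limsup_{M\to\infty}\frac{\log n(M)}{2\log M}.
\]

\begin{theorem}\label{thm:GWP}
Let $s>s_c(\omega)$. For every real $u_0\in H^s_\Lambda$, \eqref{eq:KdVIntro} has a solution $u\in C(\R;H^s_\Lambda)$. For every interval $I\ni0$ it is the only solution in $C(I;H^s_\Lambda)$. For every $T>0$ the map $u_0\mapsto u\in C([-T,T];H^s_\Lambda)$ is continuous, and it is bounded on bounded sets. Smooth data have smooth solutions.
\end{theorem}

\begin{theorem}\label{thm:IP}
Let $0<s<s_c(\omega)$, or let $s=\frac{\nu-1}2$. For every $\eps>0$ there are a smooth solution $u$ and a time $t\in(0,\eps)$ with
\[
\|u(0)\|_{H^s_\Lambda}<\eps,\qquad\|u(t)\|_{H^s_\Lambda}>\eps^{-1}.
\]
\end{theorem}

\begin{proposition}\label{prop:values}
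For every $\omega$ we have $\max(1,\frac{\nu-1}2)\leq s_c(\omega)\leq\frac{\nu+1}2$. The lower bound is attained for almost every $\omega$. The upper bound is attained on a residual set.
\end{proposition}

Thus the local solutions of \cite{Schippa} are global, and the exponent $\frac{\nu+1}2$ cannot be lowered for all $\omega$ simultaneously. For almost every $\omega$ it is lowered by half a derivative if $\nu=2$, and by a full derivative if $\nu\geq3$. In the latter case the classification for $s>0$ is complete: the equation is well-posed if and only if $s>\frac{\nu-1}2$. We do not decide the endpoint $s=s_c(\omega)$ when $s_c(\omega)>\frac{\nu-1}2$, for example $s=1$ for typical $\omega\in\R^2$. Nor do we treat $s=0$, where the norm is conserved.

\smallskip

The formula for $s_c$ has the following explanation. In unit time a wave of frequency $N$ travels a distance $N^2$. It should therefore be measured in $L^2$ on windows of length $N^2$, and frequencies below $N^{-2}$ act on it like a constant drift. For $s>s_c$ these window norms are finite and decay in $N$. Moreover, the modes of $u_0$ with $|k\cdot\omega|\leq|k|^{-2}$ add up to a $C^1$ function on the torus.

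We include transport by this function in the linear operator and treat the remaining interactions by a normal form. The resulting $H^s$ estimate is linear, with constants depending only on the initial data and the window norms. This part builds on Bourgain's resonance argument \cite{Bourgain}, in a form close to the normal forms of Babin--Ilyin--Titi \cite{BIT} and to Gubinelli's use of H\"older regularity in time \cite{Gubinelli}. Data-dependent linear operators were used for mKdV by Takaoka--Tsutsumi \cite{TT}.

The window norms are then bounded for all times by means of the Gardner transform \cite{MGK}, taken at three values of its parameter. Conserved quantities depending on a spectral parameter were used to control Sobolev norms in \cite{KVZ,KochTataru}, and in microscopic form in \cite{KV}. The closest precedent is Klaus's work \cite{Klaus} on NLS, which combines three spectral parameters, large windows and scaling. Here the length of the window grows with the frequency.

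\smallskip

\emph{Outline of the paper.} Section \ref{sec:prelim} contains the proof of Proposition \ref{prop:values} and introduces the function spaces. Section \ref{sec:proof} deduces Theorem \ref{thm:GWP} from estimates proved in the three sections after it: bilinear estimates in Section \ref{sec:bilinear}, short-time estimates in Section \ref{sec:short}, and the bound for window norms in Section \ref{sec:long}. Theorem \ref{thm:IP} is proved in Section \ref{sec:IP}.

\section{Preliminaries and function spaces}\label{sec:prelim}

\subsection{Conventions and small divisors}

We work on $\T^\nu=(\R/2\pi\Z)^\nu$ with normalized measure, and write $H^s=H^s(\T^\nu)$, $\partial=\omega\cdot\nabla$, $k_\omega=k\cdot\omega$ and $b=\nu-1$. We call $|k_\omega|$ the \emph{frequency} and, following \cite{Schippa}, $|k|$ the \emph{height} of the mode $e^{ik\cdot\theta}$. Dividing the unknown by $6$ gives
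\begin{equation}\label{eq:KdV}
\partial_tu+\partial^3u=3\partial(u^2).
\end{equation}
By the symmetry $(t,\theta)\mapsto(-t,-\theta)$ it suffices to consider positive times. Implicit constants may depend on $\omega$ and $s$.

For $C\geq1$ and $\xi\in\R$ we have
\begin{equation}\label{eq:count}
\#\{k:|k|\leq CM,\ |k_\omega-\xi|\leq CM^{-2}\}\lesssim_Cn(M).
\end{equation}
Indeed, this set splits into $O_C(1)$ parts of diameter at most $M$ on which $k_\omega$ varies by at most $M^{-2}$. Subtracting one of its elements maps each part into the set counted by $n(M)$.

\begin{proof}[Proof of Proposition \ref{prop:values}]
Fixing $b$ coordinates of $k$ shows that $1\leq n(M)\lesssim M^b$. By \eqref{eq:count}, applied to $O(M^3)$ values of $\xi$, we have $M^\nu\lesssim M^3n(M)$. This proves both bounds.

By the Borel--Cantelli lemma, almost every $\omega$ satisfies $|k_\omega|\gtrsim_\sigma|k|^{-\sigma}$ for all $k\neq0$ and every $\sigma>b$. The numbers $k_\omega$ with $|k|\leq M$ are then separated by $\gtrsim M^{-\sigma}$. Hence $n(M)\lesssim1+M^{\sigma-2}$ and $s_c\leq\max(1,\sigma/2)$.

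Finally, consider the set of $\omega$ such that, for some $M\geq j$, more than $M^{b-1/j}$ vectors $k$ satisfy $|k|\leq M$ and $|k_\omega|<M^{-2}$. This set is open, and it contains all rational vectors. On the intersection over $j\in\N$ we have $s_c=1+b/2$. Rational independence is a residual condition as well.
\end{proof}

\subsection{Frequency localization and window norms}

Fix an even $\chi\in C_c^\infty((-2,2);[0,1])$ with $\chi=1$ on $[-1,1]$. For $N\in2^\Z$ let $P_{\leq N}$ have symbol $\chi(k_\omega/N)$, and put $P_N=P_{\leq N}-P_{\leq N/2}$. The inhomogeneous decomposition is $Q_1=P_{\leq1}$ and $Q_N=P_N$ for $N\geq2$. For dyadic $M\geq1$ let $R_{\leq M}$ have symbol $\chi(|k|/M)$. We set $R_{\leq M}=0$ for $M<1$, and $R_M=R_{\leq M}-R_{\leq M/2}$.

For $r>0$ define
\[
\|f\|_{W_r}=\operatorname*{ess\,sup}_{\theta}\Big(\int_0^r|f(\theta+x\omega)|^2dx\Big)^{\frac12},\qquad
\cM_Nf(\theta)=\int_\R\frac{N|f(\theta-x\omega)|}{\langle Nx\rangle^2}\,dx.
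\]
For $r\leq r'$ we have $\|f\|_{W_r}\leq\|f\|_{W_{r'}}\leq(2r'/r)^{1/2}\|f\|_{W_r}$. Throughout, $E$ denotes $L^2$ or one of the spaces $W_r$. These norms are translation invariant, so $\cM_N$ and all the projections are uniformly bounded on $E$. Also $|\partial^jP_{\leq N}f|\lesssim_jN^j\cM_Nf$.

\begin{lemma}\label{lem:Bernstein}
The following estimates hold:
\begin{align}
\|\cM_Nf\|_{L^\infty}&\lesssim N^{1/2}\|f\|_{W_{1/N}},\label{eq:B1}\\
\|\cM_N(fg)\|_E&\lesssim N^{1/2}\|f\|_{W_{1/N}}\|g\|_E,\label{eq:B2}\\
\|f\cM_Ng\|_{L^2}&\lesssim N^{1/2}\|f\|_{W_{1/N}}\|g\|_{L^2},\label{eq:B3}\\
\|P_N(f^2)\|_E&\lesssim N^{1/2}\|f\|_{W_1}\|f-P_{\leq N/16}f\|_E\qquad(N\geq2).\label{eq:B4}
\end{align}
\end{lemma}

\begin{proof}
We have $\cM_N(f^2)\lesssim N\|f\|^2_{W_{1/N}}$, and $\|\cM_N(g^2)^{1/2}\|_E\lesssim\|g\|_E$ by Fubini. Cauchy--Schwarz now gives \eqref{eq:B1} and \eqref{eq:B2}, and \eqref{eq:B3} is dual to \eqref{eq:B2}. For \eqref{eq:B4}, put $g=P_{\leq N/16}f$ and apply \eqref{eq:B2} to $P_N(f^2)=P_N((f+g)(f-g))$.
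\end{proof}

Until the end of Section \ref{sec:long} we fix $s>s_c(\omega)$ and $0<\delta<\min(\frac14,s-s_c(\omega))$. Put
\[
r_N=\max(N^2,N^{-1}),\qquad d_N=r_N^{-\delta/2},\qquad\|f\|_Y=\sup_{N\geq1}N^\delta\|Q_Nf\|_{W_{N^2}}.
\]
Note that $\sum_{N\in2^\Z}d_N<\infty$ and $\|f\|_{W_1}\lesssim\|f\|_Y$. The \emph{resonant part} of $f$ is
\[
a=\sum_{|k|^2|k_\omega|\leq1}\hat f(k)e^{ik\cdot\theta}.
\]
Its frequencies are at most $1$, and $f-a$ has mean zero.

\begin{lemma}\label{lem:embedding}
Let $a$ be the resonant part of $f\in H^s$. Then
\[
\|f\|_Y+\|a\|_{C^1(\T^\nu)}+\sup_{N\leq1}d_N^{-1}\|P_N(f-a)\|_{W_{r_N}}\lesssim\|f\|_{H^s}.
\]
\end{lemma}

\begin{proof}
Take a Schwartz function $\phi\geq1_{[0,1]}$ with $\hat\phi$ supported in $[-1,1]$, and expand $\int\phi(x/M^2)|R_Mf(\theta+x\omega)|^2dx$. Only pairs of modes $k,l$ with $|k_\omega-l_\omega|\leq M^{-2}$ contribute. By \eqref{eq:count} and Schur's test,
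\[
\|R_Mf\|_{W_{M^2}}\lesssim Mn(M)^{1/2}\|R_Mf\|_{L^2}\lesssim M^{-\delta}\|f\|_{H^s}.
\]
Both $Q_Nf$ for $N\geq1$ and $P_N(f-a)$ for $N\leq1$ involve only dyadic heights $M\gtrsim r_N^{1/2}$. Summing over these bounds the first and the third term. For the second, \eqref{eq:count} and Cauchy--Schwarz give
$\sum_k\langle k\rangle|\hat a(k)|\lesssim\sum_MM^{1-s}n(M)^{1/2}\|f\|_{H^s}$.
\end{proof}

\subsection{Adapted function spaces}\label{sec:adapted}

Fix a real function $a\in C^1(\T^\nu)$ with frequencies at most $1$, a number $\lambda\geq1$, and an interval $I=[t_0,t_1]$ of length at most $1/\lambda$. Here and in Section \ref{sec:bilinear}, constants may depend on a bound for $\|a\|_{C^1}$, but not on $\lambda$, $I$ or $E$. Let
\[
\cL=\partial_t+\partial^3-6a\partial.
\]
If $Sf(\theta)=\int\psi(x)f(\theta-x\omega)\,dx$ with $\psi$ Schwartz, integration by parts gives
\[
[\cL,S]f(\theta)=-6\int\Big(\psi'(x)\big(a(\theta)-a(\theta-x\omega)\big)+\psi(x)\,\partial a(\theta-x\omega)\Big)f(\theta-x\omega)\,dx.
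\]
Hence, if $S$ has symbol $\phi(k_\omega/N)$ for a fixed $\phi\in C_c^\infty(\R)$, then
\begin{equation}\label{eq:comm}
|[\cL,S]f|\lesssim\cM_Nf\qquad(N\in2^\Z).
\end{equation}
The same computation applies to convolutions over $\R^\nu$, with $\omega\cdot\nabla\psi$ in place of $\psi'$. Since $a$ is Lipschitz in all directions, it shows that $[\cL,R_{\leq M}]$ is bounded on $E$, uniformly in $M$.

Let $\cD$ be the algebra of functions $f$ with $\partial_t^i\partial^jf\in L^\infty(I\times\T^\nu)$ for $i\leq1$ and all $j$. Write $|f|_E=\|f\|_{L^\infty_IE}$. For $h\in L^2_IE$ and $f\in\cD$ define
\begin{align*}
\|h\|_{\cN(E)}&=\sup_{\mu\geq\lambda}\ \inf_{B\in\cD}\Big((\mu/\lambda)^{1/2}|B|_E+\mu^{-1/2}\|h-\cL B\|_{L^2_IE}\Big),\\
\|f\|_{F(E)}&=|f|_E+\|\cL f\|_{\cN(E)}.
\end{align*}
Both are seminorms. One may think of $B$ as a normal form which removes the interactions whose resonance exceeds $\mu$. For functions whose dyadic pieces lie in the respective classes, we put
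\begin{gather*}
\|f\|_{F^0}^2=\sum_{N\geq1}\|Q_Nf\|^2_{F(L^2)},\qquad\|h\|_{\cN^0}^2=\sum_{N\geq1}\|Q_Nh\|^2_{\cN(L^2)},\\
\|f\|_G=\sup_{N\in2^\Z}d_N^{-1}\|P_Nf\|_{F(W_{r_N})}.
\end{gather*}
We have $|f|_{L^2}\lesssim\|f\|_{F^0}$. If $f$ has spatial mean zero, then also $|f|_{W_1}\lesssim\|f\|_G$.

\begin{lemma}\label{lem:linear}
\leavevmode
\begin{enumerate}
\item[(i)] $\|h\|_{\cN(E)}\leq\lambda^{-1/2}\|h\|_{L^2_IE}\leq\lambda^{-1}|h|_E$, and $\|h\|_{\cN^0}\lesssim\lambda^{-1/2}\|h\|_{L^2_IL^2}$.
\item[(ii)] $\|\cL f\|_{\cN(E)}\leq|f|_E^{1/2}|\cL f|_E^{1/2}$.
\item[(iii)] $P_{\leq N}$ and $R_{\leq M}$ are uniformly bounded on $\cN(E)$ and $F(E)$.
\item[(iv)] $\|f\|_{F^0}\lesssim\|f(t_0)\|_{L^2}+\|\cL f\|_{\cN^0}+\lambda^{-1}\|f\|_{F^0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) take $B=0$. For (ii) take the better of $B=0$ and $B=f$. If $S$ is one of the projections, then (iii) follows from the commutator bounds and the identities
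\[
Sh-\cL SB=S(h-\cL B)-[\cL,S]B,\qquad\cL Sf=S\cL f+[\cL,S]f.
\]
For $g\in\cD$, the energy identity gives $|g|_{L^2}\lesssim\|g(t_0)\|_{L^2}+\lambda^{-1/2}\|\cL g\|_{L^2_IL^2}$. Apply this to $g=Q_Nf-B$, with $\mu=\lambda$, to get
\[
\|Q_Nf\|_{F(L^2)}\lesssim\|Q_Nf(t_0)\|_{L^2}+\|\cL Q_Nf\|_{\cN(L^2)}.
\]
Since $a$ has frequencies at most $1$, the term $[\cL,Q_N]f$ involves only $Q_{N'}f$ with $N'\sim N$. Square summation proves (iv).
\end{proof}

By (i), the triangle inequality in $\cN(E)$ applies to every series converging in $L^2_IE$.

\section{Proof of the global well-posedness result}\label{sec:proof}

Here we derive Theorem \ref{thm:GWP} from Propositions \ref{prop:energy}, \ref{prop:unique} and \ref{prop:Y}.

\subsection{Existence of regular solutions}

The operator $\partial^3$ is skew-adjoint and commutes with derivatives. So the classical energy method applies; see \cite{AA} and \cite[Section 3.1]{Schippa}. It gives a local smooth solution for every smooth datum. This solution can be continued as long as its $H^\sigma$ norm stays bounded, for any fixed $\sigma>1+\frac\nu2$.

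\subsection{A priori estimates for solutions}

We call a positive sequence $m=(m_M)$, indexed by dyadic $M\geq1$, a \emph{weight} if $2m_M\leq m_{2M}\leq C_mm_M$ for some constant $C_m$. Put $\|f\|_m^2=\sum_Mm_M^2\|R_Mf\|_{L^2}^2$. For a smooth solution on $[0,T]$, Propositions \ref{prop:Y} and \ref{prop:energy} state that
\[
\left\{\begin{array}{cl}
\|u\|_{L^\infty_TY}&\lesssim(1+T)^2(1+\|u_0\|_Y)^4,\\[2pt]
\sup_{t\leq T}\|u(t)\|_m&\leq C\big(C_m,T,\|u_0\|_{H^s},\|u\|_{L^\infty_TY}\big)\|u_0\|_m.
\end{array}\right.
\]
Together with Lemma \ref{lem:embedding} this yields
\begin{equation}\label{eq:apriori}
\sup_{t\leq T}\|u(t)\|_m\leq C(C_m,T,\|u_0\|_{H^s})\|u_0\|_m,
\end{equation}
with $C$ nondecreasing in its arguments. Taking $m_M=M^\sigma$ shows that smooth solutions are global.

\subsection{Conclusion of global well-posedness}

Uniqueness is Proposition \ref{prop:unique}. Let smooth data $u_0^j$ converge to $u_0$ in $H^s$. Their tails in $H^s$ are uniformly small. Hence there is a sequence $\gamma_M\uparrow\infty$ with $\gamma_{2M}\leq2\gamma_M$ such that $\sup_j\|u_0^j\|_m<\infty$ for $m_M=M^s\gamma_M$. This is a weight because $s>1$.

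By \eqref{eq:apriori}, the solutions $u^j(t)$, $t\leq T$, lie in a compact subset of $H^s$. By the equation, $\partial_tu^j$ is bounded in $H^{-\nu-3}$. The Arzel\`a--Ascoli theorem shows that $(u^j)$ is precompact in $C([0,T];H^s)$. Every limit point solves \eqref{eq:KdV} with datum $u_0$, so by uniqueness the whole sequence converges. This gives existence, and \eqref{eq:apriori} with $m_M=M^s$ gives boundedness.

Finally, let $u_0^j\to u_0$ be any convergent sequence in $H^s$. By what we have shown, there are smooth data within $1/j$ of $u_0^j$ whose solutions are within $1/j$ of $u^j$ in $C([0,T];H^s)$. These smooth solutions converge to $u$, and hence so does $u^j$. \hfill$\Box$

\section{Bilinear estimates in adapted function spaces}\label{sec:bilinear}

The normal form rests on the identity
\begin{equation}\label{eq:Leibniz}
\cL(z_1z_2)=3\partial(\partial z_1\,\partial z_2)+z_1\cL z_2+z_2\cL z_1.
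\end{equation}
It holds for any $a$, because $\partial_t-6a\partial$ is a derivation.

\begin{proposition}\label{prop:dyadic}
Let $N_1,N_2,N_3\in2^\Z$ have minimum $L$ and maximum $N_{\max}$. Let $f_i\in\cD$ have frequencies in $[N_i/2,2N_i]$ for $i=1,2$. If $E\neq L^2$, assume that $N_1\leq N_2$. With $E_1=W_{1/L}$ and $E_2=E$,
\[
\|\partial P_{N_3}(f_1f_2)\|_{\cN(E)}\lesssim\lambda^{-1/2}\frac{N_3}{N_{\max}}\Big(|f_1|_{E_1}\|f_2\|_{F(E_2)}+\|f_1\|_{F(E_1)}|f_2|_{E_2}\Big).
\]
\end{proposition}

\begin{proof}
Denote the bracket by $\Gamma$. Put $h=\partial P_{N_3}(f_1f_2)$, $\Omega=N_1N_2N_3$ and $c=L^{1/2}N_3\Omega^{-1/2}$. We may assume $h\neq0$. Then the two largest $N_i$ are comparable, so $c\sim N_3/N_{\max}$. We have
\begin{equation}\label{eq:product}
\|\cM_{N_3}(\cM_{N_1}g_1\cdot\cM_{N_2}g_2)\|_E\lesssim L^{1/2}\|g_1\|_{E_1}\|g_2\|_{E_2}
\end{equation}
by \eqref{eq:B1} if $L=N_1$, by \eqref{eq:B2} if $L=N_3$, and otherwise by \eqref{eq:B3}. In particular $|h|_E\lesssim c\,\Omega^{1/2}\Gamma$. For $\mu\geq\Omega$ the choice $B=0$ therefore gives the claimed bound.

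Now let $\lambda\leq\mu<\Omega$. We use the definition of $\|\cL f_i\|_{\cN(E_i)}$ at the level $\Omega$. It provides $g_i=f_i-B_i\in\cD$ with
\begin{equation}\label{eq:split}
|f_i-g_i|_{E_i}\leq(\lambda/\Omega)^{1/2}\|f_i\|_{F(E_i)},\qquad\|\cL g_i\|_{L^2_IE_i}\leq\Omega^{1/2}\|f_i\|_{F(E_i)}.
\end{equation}
If $|B_i|_{E_i}>|f_i|_{E_i}$, then $g_i=0$ also satisfies \eqref{eq:split}. So we may assume $|g_i|_{E_i}\leq2|f_i|_{E_i}$.

Let $\tilde P_N=P_{N/2}+P_N+P_{2N}$, so that $\tilde P_{N_i}f_i=f_i$. Set
\[
z_i=\partial^{-1}\tilde P_{N_i}g_i,\qquad B=\tfrac13P_{N_3}(z_1z_2).
\]
We have $|z_i|\lesssim N_i^{-1}\cM_{N_i}g_i$ pointwise, and \eqref{eq:comm} gives $|\cL z_i|\lesssim N_i^{-1}\cM_{N_i}(|\cL g_i|+|g_i|)$. Since $L^{1/2}(N_1N_2)^{-1}=c\,\Omega^{-1/2}$, \eqref{eq:product} yields $|B|_E\lesssim c\,\Omega^{-1/2}\Gamma$. By \eqref{eq:Leibniz},
\begin{align*}
h-\cL B={}&\partial P_{N_3}\big(\tilde P_{N_1}(f_1-g_1)\,\tilde P_{N_2}f_2+\tilde P_{N_1}g_1\,\tilde P_{N_2}(f_2-g_2)\big)\\
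&-\tfrac13P_{N_3}(z_1\cL z_2+z_2\cL z_1)-\tfrac13[\cL,P_{N_3}](z_1z_2).
\end{align*}
We estimate this in $L^2_IE$ by \eqref{eq:comm}, \eqref{eq:product} and \eqref{eq:split}. The first line contributes at most a constant times $|I|^{1/2}c\,\Omega^{1/2}(\lambda/\Omega)^{1/2}\Gamma\leq c\,\Gamma$. The second contributes at most a constant times $c\,\Omega^{-1/2}\Omega^{1/2}\Gamma$. As $\lambda\leq\mu<\Omega$, we conclude that
\[
(\mu/\lambda)^{1/2}|B|_E+\mu^{-1/2}\|h-\cL B\|_{L^2_IE}\lesssim\lambda^{-1/2}c\,\Gamma.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:bilinear}
If $f$ has spatial mean zero, then
\[
\|\partial(fg)\|_{\cN^0}\lesssim\lambda^{-1/2}\|f\|_G\|g\|_{F^0}.
\]
\end{proposition}

\begin{proof}
Normalize $\|f\|_G=\|g\|_{F^0}=1$. By \eqref{eq:B2} we have $|\partial Q_1(fg)|_{L^2}\lesssim1$, which suffices by Lemma \ref{lem:linear}(i). For an output frequency $N_3\geq2$ we decompose
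\[
f=\sum_{N_1\in2^\Z}P_{N_1}f,\qquad g=P_{\leq N_3^{-2}}g+\sum_{N_2>N_3^{-2}}P_{N_2}g.
\]
These series converge in $L^\infty_IW_1$ and $L^\infty_IL^2$, respectively. The first part of $g$ interacts only with $N_1\sim N_3$, and \eqref{eq:B3} gives
\[
|\partial P_{N_3}(P_{N_1}f\,P_{\leq N_3^{-2}}g)|_{L^2}\lesssim|P_{N_1}f|_{W_{N_3^2}}\lesssim N_3^{-\delta}.
\]
This is square summable, and Lemma \ref{lem:linear}(i) applies.

In the remaining nonzero terms we have $1/L\lesssim r_{N_1}$. This is clear if $L=N_1$ or $L=N_3$. If $L=N_2$, then $N_1\gtrsim N_3$ and $1/L\leq N_3^2$. Proposition \ref{prop:dyadic} therefore gives
\[
\|\partial P_{N_3}(P_{N_1}f\,P_{N_2}g)\|_{\cN(L^2)}\lesssim\lambda^{-1/2}\frac{N_3}{N_{\max}}\,d_{N_1}\|P_{N_2}g\|_{F(L^2)}.
\]
By Lemma \ref{lem:linear}(iii), the last factor is $O(1)$ also for $N_2\leq1$. For $N_2\geq N_3/8$ we sum $d_{N_1}$ over $N_1$, and then use Schur's test with the kernel $N_3/N_2$. For $N_2<N_3/8$ we have $N_1\sim N_3$, and there are $O(\log N_3)$ values of $N_2$. These terms contribute $O(\lambda^{-1/2}N_3^{-\delta}\log N_3)$, which is square summable.
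\end{proof}

\section{Short-time estimates}\label{sec:short}

In this section $u\in C([0,T];H^s)$ solves \eqref{eq:KdV}, and constants may depend on a number
\[
K\geq T+\|u_0\|_{H^s}+\|u\|_{L^\infty_TY}.
\]
Let $a$ be the resonant part of $u_0$, and put $v=u-a$. We use the spaces of Section \ref{sec:adapted} with this $a$ and with $I\subseteq[0,T]$. The mean of $u$ is conserved, so $v$ has mean zero. Moreover $\|v(t)\|_Y\lesssim1$ and
\begin{equation}\label{eq:v}
\cL v=3\partial(v^2)+6v\,\partial a+e,\qquad e=3\partial(a^2)-\partial^3a.
\end{equation}
Since $u\in L^\infty_TW_1$, both $P_{\leq N}u$ and $P_{\leq N}(u^2)$ are bounded functions. By the equation, all dyadic pieces of $v$ lie in $\cD$.

\subsection{Nonlinear estimates in window norms}

\begin{proposition}\label{prop:G}
There is $\lambda_0=\lambda_0(K)$ such that $\|v\|_G\lesssim1$, uniformly in $\lambda\geq\lambda_0$ and $I$.
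\end{proposition}

\begin{proof}
Put $x_N=d_N^{-1}\|P_Nv\|_{F(W_{r_N})}$. For $N\leq1$, equation \eqref{eq:KdV} gives $\|\partial_tP_Nv\|_{L^\infty}\lesssim N$, hence $\|\partial_tP_Nv\|_{W_{1/N}}\lesssim N^{1/2}\leq d_N$. Using Lemma \ref{lem:embedding} at $t=0$, and the $Y$ bound for $N\geq2$, we obtain
\begin{equation}\label{eq:Zbound}
|P_Nv|_{W_{r_N}}\lesssim d_N\qquad(N\in2^\Z).
\end{equation}
For $N\leq1$ it follows that $|\cL P_Nv|_{W_{r_N}}\lesssim d_N$, and so $x_N\lesssim1$.

For $N\geq2$ we write
\[
\cL P_Nv=3\partial P_N(v^2)+[\cL,P_N]v+P_N(6v\,\partial a+e).
\]
The last two terms involve only $Q_{N'}v$ with $N'\sim N$, and $P_Ne=0$ for $N\geq8$. Thus they are $O(d_N)$ in $W_{N^2}$. By \eqref{eq:B4}, the first term is $O(N^{3/2}d_N)$. Lemma \ref{lem:linear}(ii) gives the preliminary bound $x_N\lesssim N^{3/4}$.

Next we expand $v^2$ into products $P_{N_1}v\,P_{N_2}v$ with $N_1\leq N_2$. Only $N_2\geq N/8$ contributes. Then $N^2\lesssim r_{N_2}$, and $L=\min(N_1,N)$ satisfies $1/L\leq r_{N_1}$. Also $d_{N_2}\lesssim d_N$. Proposition \ref{prop:dyadic} with $E=W_{N^2}$ and \eqref{eq:Zbound} yield
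\[
x_N\lesssim1+\lambda^{-1/2}\sum_{N_2\geq N/8}\frac N{N_2}\sum_{N_1\leq N_2}d_{N_1}(x_{N_1}+x_{N_2}).
\]
For $N_*\geq1$ put $\rho_N=1+(N/N_*)^{3/4}$ and $X=\sup_Nx_N/\rho_N$. By the preliminary bound, $X$ is finite. Since $\sum_{N_2\geq N/8}(N/N_2)\rho_{N_2}\lesssim\rho_N$, we get $X\lesssim1+\lambda^{-1/2}X$, uniformly in $N_*$. For large $\lambda$ this gives $X\lesssim1$. It remains to let $N_*\to\infty$.
\end{proof}

\subsection{Energy estimates}

\begin{proposition}\label{prop:energy}
If $u$ is smooth and $m$ is a weight, then
\[
\sup_{t\leq T}\|u(t)\|_m\leq C(K,C_m)\|u_0\|_m.
\]
\end{proposition}

\begin{proof}
Constants may now depend on $C_m$. By the definition of a weight, the map $(y_M)\mapsto(\sum_{M'\geq M/8}y_{M'})$ is bounded for the norm $\|m_My_M\|_{\ell^2}$. We use this repeatedly. From \eqref{eq:v},
\[
\cL R_Mv=3R_M\partial(v^2)+6h_M+R_Me,\qquad h_M=R_M\partial(av)-a\,\partial R_Mv.
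\]

For the first term we write $v^2=\sum_{M'}R_{M'}v\cdot(R_{\leq M'}+R_{\leq M'/2})v$. Only $M'\geq M/8$ contributes. Lemma \ref{lem:linear}(iii) and Propositions \ref{prop:bilinear} and \ref{prop:G} give
\begin{equation}\label{eq:tame}
\|R_M\partial(v^2)\|_{\cN^0}\lesssim\lambda^{-1/2}\sum_{M'\geq M/8}\|R_{M'}v\|_{F^0}.
\end{equation}
The same decomposition shows $\|a^2\|_m\lesssim\|a\|_{L^\infty}\|a\|_m$. As $a$ has frequencies at most $1$, we get $\|e\|_m\lesssim\|a\|_m\leq\|u_0\|_m$.

In $h_M$ we split $v=v_{\rm lo}+v_{\rm hi}$, where $v_{\rm lo}=R_{\leq M/16}v$. The contribution of $v_{\rm hi}$ is $[R_M,a\partial]v_{\rm hi}+R_M(v_{\rm hi}\partial a)$, whose $L^2$ norm is $O(\|v_{\rm hi}\|_{L^2})$. The contribution of $v_{\rm lo}$ is $\sum_{M'\sim M}R_M\partial(R_{M'}a\cdot v_{\rm lo})$. Here
\[
\|v_{\rm lo}\|_{W_{M^2}}+\|\partial v_{\rm lo}\|_{W_{M^2}}\lesssim\sum_{1\leq N\lesssim M}N\cdot\frac MN\,\|Q_Nv\|_{W_{N^2}}\lesssim M.
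\]
By the definition of the resonant part, $R_{M'}a$ has frequencies $O(M^{-2})$. So $R_{M'}a$ and $\partial R_{M'}a$ are pointwise $O(\cM_{M^{-2}}R_{M'}a)$, and \eqref{eq:B3} gains a factor $M^{-1}$. Altogether,
\[
\|h_M\|_{L^2}\lesssim\sum_{M'\geq M/8}\big(\|R_{M'}v\|_{L^2}+\|R_{M'}a\|_{L^2}\big).
\]

Let $X^2=\sum_Mm_M^2\|R_Mv\|_{F^0}^2$, which is finite by smoothness. By Lemma \ref{lem:linear}(i) and (iv), \eqref{eq:tame}, and the bounds for $e$ and $h_M$,
\[
X\lesssim\|v(t_0)\|_m+\|u_0\|_m+\lambda^{-1/2}X.
\]
For large $\lambda=\lambda(K,C_m)$ we obtain $\sup_{t\in I}\|v(t)\|_m\lesssim\|v(t_0)\|_m+\|u_0\|_m$. Iterating over $\lceil\lambda T\rceil$ intervals finishes the proof.
\end{proof}

\begin{proposition}\label{prop:unique}
Two solutions $u_1,u_2\in C([0,T];H^s)$ with the same initial datum coincide.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:embedding}, Proposition \ref{prop:G} applies to both $v_i=u_i-a$. The difference $w=u_1-u_2$ satisfies
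\[
\cL w=3\partial((v_1+v_2)w)+6w\,\partial a.
\]
For $N\geq2$ we have $|Q_Nw|_{L^2}=O(N^{-s})$, and \eqref{eq:KdV} and \eqref{eq:B4} give $|\cL Q_Nw|_{L^2}=O(N^{3/2-s})$. By Lemma \ref{lem:linear}(ii), $\|Q_Nw\|_{F(L^2)}=O(N^{3/4-s})$. Since $s>1$, the norm $\|w\|_{F^0}$ is finite. Lemma \ref{lem:linear} and Proposition \ref{prop:bilinear} now give
\[
\|w\|_{F^0}\lesssim\|w(t_0)\|_{L^2}+\lambda^{-1/2}\|w\|_{F^0}.
\]
Taking $\lambda$ large and iterating shows that $w=0$.
\end{proof}

\section{Long-time estimates}\label{sec:long}

\begin{proposition}\label{prop:Y}
Every smooth solution of \eqref{eq:KdV} on $[0,T]$ satisfies
\[
\|u\|_{L^\infty_TY}\lesssim(1+T)^2(1+\|u_0\|_Y)^4.
\]
\end{proposition}

The proof does not use quasi-periodicity. We argue on each line separately, with $q(t,x)=u(t,\theta+x\omega)$. In this section the projections and window norms are those of $\R$, primes denote $x$-derivatives, and constants depend only on $\delta$. For $\tau\geq1$ let
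\[
\|f\|_{Y_\tau}=\sup_{N\geq1}N^\delta\|Q_Nf\|_{W_{\tau N^2}}.
\]

\begin{lemma}\label{lem:small}
Let $q$ be a real solution of $q_t+q'''=6qq'$ on $[0,t_1]\times\R$, bounded together with all its derivatives. If $\eta=\sup_{t\leq t_1}\|q(t)\|_{Y_\tau}$ is sufficiently small, depending only on $\delta$, then
\[
\eta^2\lesssim\|q(0)\|_{Y_\tau}^2+\Big(\eta+\frac{1+t_1}\tau\Big)\eta^2.
\]
\end{lemma}

\begin{proof}
Fix a dyadic $N\geq1$. Put $r=\tau N^2$, $\|\cdot\|=\|\cdot\|_{W_r}$ and $p=P_{\leq N}q$. We have
\begin{equation}\label{eq:pieces}
\|Q_{N'}q\|\lesssim\eta\,(N')^{-\delta}\max(1,N/N'),\qquad\|q\|_{W_1}\lesssim\eta.
\end{equation}

\emph{Step 1: the Gardner transform.} Let $\eps=j/N$ with $j\in\{1,2,3\}$. The operator $A=(1+\eps\partial_x)^{-1}$ is convolution with $\eps^{-1}e^{-x/\eps}1_{x>0}$, and $\eps\partial_xA=1-A$. Thus $\partial_xA$ has norm $O(\min(N,N'))$ on functions with frequencies $O(N')$. Put $\ell=Aq$. From \eqref{eq:pieces} and \eqref{eq:B1},
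\[
\|q\|+\|p\|+\|\ell\|+\|\ell'\|\lesssim\eta N,\quad\|q-p\|+\|q-\ell\|\lesssim\eta,\quad\|p\|_{L^\infty}+\|\ell\|_{L^\infty}\lesssim\eta N^{\frac12}.
\]
For small $\eta$, the map $w\mapsto\ell-\eps^2A(w^2)$ is a contraction on a ball of radius $O(\eta N^{1/2})$ in $C_b(\R)$. Its fixed point is real and solves
\[
q=w+\eps w'+\eps^2w^2.
\]
By the implicit function theorem, applied to translates in $t$ and $x$, the function $w$ is smooth with bounded derivatives. Direct substitution gives Gardner's identity \cite{MGK}:
\[
q_t+q'''-6qq'=(1+\eps\partial_x+2\eps^2w)\big(w_t+w'''-6(w+\eps^2w^2)w'\big).
\]
The first factor is injective on bounded functions, because $2\eps^2\|w\|_{L^\infty}<1$. So the second factor vanishes, and multiplying it by $2w$ gives
\begin{equation}\label{eq:conservation}
\partial_t(w^2)+(w^2)'''=J',\qquad J=3(w')^2+4w^3+3\eps^2w^4.
\end{equation}

\emph{Step 2: expansion of density and flux.} Put $g=w-\ell=-\eps^2A(w^2)$. The fixed point equation gives $\|w\|\leq2\|\ell\|$. Hence
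\[
\|w^2\|+\|p^2\|\lesssim\eta^2N^{3/2},\qquad\|g\|+\eps\|g'\|\lesssim\eta^2N^{-1/2},\qquad\|w-p\|\lesssim\eta.
\]
Let $\phi(x)=\phi_0((x-x_0)/r)$, where $\phi_0$ is one of $\chi,\chi',\chi'''$ and $x_0\in\R$. Then $\int|\phi f_1f_2|\lesssim\|f_1\|\|f_2\|$. Both $|\ell w^2-p^3|$ and $|w^3-p^3|$ are at most a constant times $(|\ell-p|+|w-p|)(w^2+p^2)$. Their integrals against $|\phi|$ are therefore $O(\eta^3N^{3/2})$. Since $g+\eps g'=-\eps^2w^2$,
\[
\int\phi\ell g=-\eps^2\int\phi\ell w^2+\eps\int(\phi\ell)'g=-\eps^2\int\phi p^3+O(\eta^3N^{-1/2}).
\]
Inserting $w=\ell+g$, we obtain
\begin{align}
\int\phi w^2&=\int\phi\ell^2-2\eps^2\int\phi p^3+O(\eta^3N^{-1/2}),\label{eq:density}\\
\int\phi J&=3\int\phi(\ell')^2+4\int\phi p^3+O(\eta^3N^{3/2}).\label{eq:flux}
\end{align}

\emph{Step 3: cancellation.} We now indicate the dependence on $j$ by an index. Take $(c_1,c_2,c_3)=(5,-8,3)$, and put $\rho=\sum_jc_jw_j^2$ and $\mathcal J=\sum_jc_jJ_j$. As $\sum_jc_j=\sum_jj^2c_j=0$, the terms with $p^3$ cancel in both sums.

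Let $D=N^{-1}\partial_x$ and $f=A_1A_2A_3q$. Then $\ell_j=\prod_{i\neq j}(1+iD)f$, where $i\in\{1,2,3\}$. Expanding the squares gives
\[
\sum_jc_j\ell_j^2=120(D^2f)^2+D\big(2f^2+24fDf+72(Df)^2\big).
\]
The same identity holds for $\ell_j'$ and $f'$. The functions $f,Df,f',Df'$ all have norm $O(\eta N)$. After integration against $\phi$, the total derivatives thus contribute $O((Nr)^{-1}\eta^2N^2)=O(\tau^{-1}\eta^2N^{-1})$. Furthermore, by \eqref{eq:pieces},
\begin{equation}\label{eq:D2f}
\|D^2f\|+\|D^3f\|\lesssim\sum_{N'\geq1}\min(1,N'/N)^2\|Q_{N'}q\|\lesssim N^{-\delta}\|q(t)\|_{Y_\tau}.
\end{equation}
Since $2\delta\leq\frac12$, \eqref{eq:density} and \eqref{eq:flux} become
\[
\int\phi\rho=120\int\phi(D^2f)^2+O\big((\eta+\tau^{-1})\eta^2N^{-2\delta}\big),\qquad\int\phi\mathcal J=O(\eta^2N^{2-2\delta}).
\]
Now let $\phi_0=\chi$. By \eqref{eq:conservation} and these bounds for $\chi'$ and $\chi'''$,
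\[
\frac d{dt}\int\phi\rho=\int\phi'''\rho-\int\phi'\mathcal J=O(\tau^{-1}\eta^2N^{-2\delta}).
\]
We integrate in time, use \eqref{eq:D2f} at $t=0$, and take the supremum over $x_0$. The result is
\[
N^{2\delta}\|D^2f(t)\|^2\lesssim\|q(0)\|_{Y_\tau}^2+\Big(\eta+\frac{1+t_1}\tau\Big)\eta^2.
\]
For $N\geq2$, the function $Q_Nq$ is the convolution of $D^2f$ with a kernel of $L^1$ norm $O(1)$. Hence $\|Q_Nq\|\lesssim\|D^2f\|$, which gives the required bound.

For $N=1$ we use $w_1$ alone. By \eqref{eq:conservation}--\eqref{eq:flux}, the integral $\int\phi w_1^2$ equals $\int\phi\ell_1^2+O(\eta^3)$ and has time derivative $O(\tau^{-1}\eta^2)$. Since $\|Q_1q\|\lesssim\|\ell_1\|\lesssim\|q\|_{Y_\tau}$, the same bound follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Y}]
For solutions as in Lemma \ref{lem:small}, the function $t\mapsto\|q(t)\|_{Y_\tau}$ is continuous. A continuity argument gives $c\in(0,1)$ with the following property: if $\|q(0)\|_{Y_\tau}\leq c$ and $1+t_1\leq c\tau$, then $\|q(t)\|_{Y_\tau}\leq1$ on $[0,t_1]$.

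For dyadic $\kappa\geq1$ consider the solution $q^\kappa(t,x)=\kappa^{-2}q(\kappa^{-3}t,\kappa^{-1}x)$, with $t_1=\kappa^3T$ and $\tau=\kappa^3(1+T)/c$. At corresponding times,
\begin{equation}\label{eq:scaling}
\|P_Nq^\kappa\|_{W_r}=\kappa^{-3/2}\|P_{\kappa N}q\|_{W_{r/\kappa}},
\end{equation}
and likewise for $P_{\leq N}$. Since $\|P_{\leq\kappa}q\|_{W_{\kappa^2}}\lesssim\kappa\|q\|_Y$, it follows that
\[
\|q^\kappa(0)\|_{Y_\tau}\lesssim\kappa^{-1/2}(1+T)^{1/2}\|u_0\|_Y.
\]
This is at most $c$ for a suitable $\kappa\sim(1+T)(1+\|u_0\|_Y)^2$. Then $\|q^\kappa\|_{Y_\tau}\leq1$ on $[0,t_1]$. By \eqref{eq:scaling}, we get $\|Q_Nq(t)\|_{W_{N^2}}\lesssim\kappa^{3/2}\min(1,(\kappa/N)^\delta)$ for $t\leq T$. Hence $\|q(t)\|_Y\lesssim\kappa^2$, uniformly in $\theta$.
\end{proof}

\section{Norm inflation below the threshold}\label{sec:IP}

We first show that, without norm inflation, the flow would be Lipschitz in $L^2$ on a small ball of $H^s$. We then rule this out in both cases of Theorem \ref{thm:IP}. Recall that smooth solutions are global by Theorem \ref{thm:GWP}.

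\subsection{Reduction to a Lipschitz estimate}

Let $u$ be a smooth solution. Let $\tilde u\in\cD$ be real, with \emph{residual} $\mathcal R=\partial_t\tilde u+\partial^3\tilde u-3\partial(\tilde u^2)$. The difference $z=u-\tilde u$ satisfies $\frac d{dt}\int z^2=6\int z^2\partial\tilde u-2\int z\mathcal R$. Hence
\begin{equation}\label{eq:stability}
\|z(t)\|_{L^2}\leq e^{3t\|\partial\tilde u\|_{L^\infty}}\big(\|z(0)\|_{L^2}+\|\mathcal R\|_{L^1([0,t];L^2)}\big).
\end{equation}

\begin{lemma}\label{lem:Lipschitz}
Let $s>0$, and suppose that the conclusion of Theorem \ref{thm:IP} fails for some $\eps$. Then there is $K$ such that any two smooth solutions with $\|u_i(0)\|_{H^s}<\eps/2$ satisfy
\begin{equation}\label{eq:Lipschitz}
\|u_1(t)-u_2(t)\|_{L^2}\leq K\|u_1(0)-u_2(0)\|_{L^2}\qquad(0<t<\eps).
\end{equation}
\end{lemma}

\begin{proof}
Let $u$ be a smooth solution with $\|u(0)\|_{H^s}<\eps/2$. By the energy method, the linearized equation $\partial_tw+\partial^3w=6\partial(uw)$ has a smooth solution for every real smooth datum. Normalize $\|w(0)\|_{L^2}=1$.

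Since $\nu\geq2$, Dirichlet's theorem gives $k^j\in\Z^\nu$ with $|k^j|\to\infty$ and $k^j_\omega\to0$. Put
\[
\alpha_j=\tfrac\eps2|k^j|^{-s},\qquad\tilde u_j=u+\alpha_j\cos(k^j\cdot\theta)\,w.
\]
The residual is $O(\alpha_j|k^j_\omega|+\alpha_j^2)=o(\alpha_j)$, and $\partial\tilde u_j$ is uniformly bounded. By \eqref{eq:stability}, the solution $u^j$ with datum $\tilde u_j(0)$ equals $\tilde u_j+o(\alpha_j)$ in $L^2$. For large $j$ we have $\|\tilde u_j(0)\|_{H^s}<\eps$. Keeping only the heights $|k|\geq|k^j|/2$, we find
\[
\eps^{-1}\geq\liminf_{j\to\infty}\|u^j(t)\|_{H^s}\geq2^{-s-3/2}\eps\|w(t)\|_{L^2}.
\]
So the linearized flow is bounded on $L^2$ by $K=2^{s+3/2}\eps^{-2}$.

Now join $u_1(0)$ to $u_2(0)$ by a segment. Applying \eqref{eq:stability} to $u+hw$, whose residual is $O(h^2)$, shows that the solution is differentiable in $L^2$ along the segment, with derivative given by the linearized flow. The mean value inequality yields \eqref{eq:Lipschitz}.
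\end{proof}

\subsection{The case $0<s<s_c(\omega)$}

We contradict \eqref{eq:Lipschitz} by letting a low frequency shift the phase of a high one, as in Koch--Tzvetkov \cite{KochTzvetkov}. Let $M\to\infty$ along integers with $M^{s-1}n(M)^{-1/2}\to0$. Let $S$ be the set counted by $n(M)$, and put
\[
A=\frac1{n(M)}\sum_{k\in S}e^{ik\cdot\theta},\qquad\alpha=\|A\|_{L^2}=n(M)^{-1/2}.
\]
The function $A$ is real, with $\|\partial^jA\|_{L^\infty}\leq M^{-2j}$ and $\|\partial^jA\|_{L^2}\leq M^{-2j}\alpha$. The Fourier coefficients of $A^2$ sum to $1$. They are supported in $S+S$, which has $O(n(M))$ elements by \eqref{eq:count}. Hence $\|A^2\|_{L^2}\gtrsim\alpha$.

Fix $\Theta\geq1$ and $t_*\in(0,\eps)$. Put
\[
N=M\omega_1,\qquad\varphi=M\theta_1+N^3t,\qquad\beta=\frac\Theta{Nt_*},\qquad\gamma=\frac1{6Nt_*}.
\]
For $\iota\in\{0,1\}$ and $0\leq t\leq t_*$ let $A_\iota=Ae^{i\iota tA/t_*}$ and
\[
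\tilde u_\iota=\iota\gamma A+\beta\operatorname{Re}(A_\iota e^{i\varphi})-\frac{\beta^2}{2N^2}\operatorname{Re}(A_\iota^2e^{2i\varphi}).
\]
Two cancellations occur in the residual. Since $6\gamma N=1/t_*$, the term $\beta\operatorname{Re}(\partial_tA_\iota e^{i\varphi})$ cancels the nonlinear term $6\iota\gamma\beta A\operatorname{Re}(iNA_\iota e^{i\varphi})$. Since $(\partial_t+\partial^3)e^{2i\varphi}=-6iN^3e^{2i\varphi}$, the last summand of $\tilde u_\iota$ cancels the nonlinear term $3\beta^2\operatorname{Re}(iNA_\iota^2e^{2i\varphi})$. What remains is $-3\beta N^2\operatorname{Re}(\partial A_\iota e^{i\varphi})$, plus terms that are $o(\beta\alpha)$ in $L^2$ as $M\to\infty$. For large $M$ we thus have
\[
\|\mathcal R(t)\|_{L^2}\leq7\omega_1^2\beta\alpha,\qquad\|\partial\tilde u_\iota\|_{L^\infty}\leq2\Theta/t_*.
\]

Let $u^\iota$ be the solution with datum $\iota\gamma A+\beta A\cos(M\theta_1)$. The $H^s$ norms of these data are $O(\beta M^s\alpha)$, which tends to zero. By \eqref{eq:stability}, $\|(u^\iota-\tilde u_\iota)(t_*)\|_{L^2}\leq8\omega_1^2t_*e^{6\Theta}\beta\alpha$ for large $M$.

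At time $t_*$, with $H=A(e^{iA}-1)$, we have in $L^2$
\[
\tilde u_1-\tilde u_0=\gamma A+\beta\operatorname{Re}(He^{i\varphi})+o(\beta\alpha).
\]
One integration by parts gives $\int H^2e^{2i\varphi}=o(\alpha^2)$, and $|H|\geq A^2/2$. So $\|\operatorname{Re}(He^{i\varphi})\|_{L^2}\geq c\alpha$ for large $M$, with $c>0$ independent of $\Theta$ and $t_*$. The data differ by $\gamma\alpha=\beta\alpha/(6\Theta)$ in $L^2$. Dividing \eqref{eq:Lipschitz} by $\beta\alpha$ and letting $M\to\infty$, we obtain
\[
c\leq\frac{K+1}{6\Theta}+16\omega_1^2t_*e^{6\Theta}.
\]
This is false if we first take $\Theta$ large and then $t_*$ small.

\subsection{The case $s=b/2$}

Here we place large solitons in thin tubes. The use of solitons with nearby speeds to show instability goes back to \cite{BKPSV}. For $\kappa>0$ the function
\[
U_\kappa(t,x)=-2\kappa^2\operatorname{sech}^2(\kappa(x-4\kappa^2t))
\]
solves $q_t+q'''=6qq'$. We have $\|\partial_\kappa U_\kappa(0)\|_{L^2(\R)}\sim\kappa^{1/2}$. Differentiating the speed adds a term of norm $\sim t\kappa^{7/2}$. With $t_*=\eps/2$ we can therefore fix $\kappa$ so large that
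\begin{equation}\label{eq:soliton}
\|\partial_\kappa U_\kappa(t_*)\|_{L^2(\R)}>K\|\partial_\kappa U_\kappa(0)\|_{L^2(\R)}.
\end{equation}

On $\R^b$ let $\psi(y)=J^{-1}\sum_{j=1}^J\chi(2^j|y|)$. This function is supported in the unit ball and equals $1$ near the origin. By almost orthogonality, $\|\psi\|_{\dot H^{b/2}}\lesssim J^{-1/2}$. Take a real $\zeta\in C_c^\infty(\R^b)\setminus\{0\}$ supported in $\{\psi=1\}$. For small $h$ let $V_h(\cdot,\cdot,y)$ be the solution on the line with datum
\[
\psi(y)U_\kappa(0)+U_{\kappa+h\zeta(y)}(0)-U_\kappa(0).
\]
KdV is globally well-posed in $H^j(\R)$ for every integer $j\geq2$ \cite{BonaSmith}. So $V_h$ is continuous in $(t,y)$ with values in each of these spaces. It vanishes for $|y|\geq1$, and $V_h-V_0=U_{\kappa+h\zeta(y)}-U_\kappa$. Taking $J$ large and then $h$ small makes $\||D_y|^{b/2}V_h(0)\|_{L^2(\R^\nu)}$ as small as we wish.

We use the coordinates $\theta=x\omega+(0,y)$, in which $\partial=\partial_x$. Fix $\ell\geq1$. By rational independence, the tube $\{|x|\leq2\ell,\ |y|\leq\varrho\}$ injects into $\T^\nu$ for small $\varrho$. On this tube put
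\[
\tilde u_h=\chi(x/\ell)\,V_h(t,x,y/\varrho),
\]
and extend by zero. The lattice translates of the tube are disjoint. Hence the $H^s(\T^\nu)$ norm of $\tilde u_h(0)$ is at most a constant, independent of $\ell$ and $\varrho$, times its $H^s(\R^\nu)$ norm. For fractional $s$ this follows from the Gagliardo seminorm, since each difference involves at most two translates. Scaling in $y$ now gives
\[
\limsup_{\varrho\to0}\|\tilde u_h(0)\|_{H^{b/2}}\lesssim\||D_y|^{b/2}V_h(0)\|_{L^2(\R^\nu)}.
\]
So \eqref{eq:Lipschitz} applies to the solutions with data $\tilde u_h(0)$ and $\tilde u_0(0)$.

On $[0,t_*]$, the functions $\partial\tilde u_h$ are bounded independently of $\ell$ and $\varrho$. The residual comes only from the cutoff in $x$. Its $L^2$ norm is $\varrho^{b/2}o(1)$ as $\ell\to\infty$, uniformly in $\varrho$. We combine \eqref{eq:stability} with \eqref{eq:Lipschitz}, divide by $\varrho^{b/2}$, and let first $\varrho\to0$ and then $\ell\to\infty$. This gives
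\[
\|(V_h-V_0)(t_*)\|_{L^2(\R^\nu)}\leq K\|(V_h-V_0)(0)\|_{L^2(\R^\nu)}.
\]
Dividing by $|h|$ and letting $h\to0$ contradicts \eqref{eq:soliton}. This completes the proof of Theorem \ref{thm:IP}. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{AA} S. Aitzhan and D. M. Ambrose, \emph{Local well-posedness of the Benjamin--Ono equation with spatially quasiperiodic data}, preprint, 2024.

\bibitem{BIT} A. Babin, A. Ilyin and E. Titi, \emph{On the regularization mechanism for the periodic Korteweg--de Vries equation}, Comm. Pure Appl. Math. 64 (2011).

\bibitem{BDGL} I. Binder, D. Damanik, M. Goldstein and M. Luki\'c, \emph{Almost periodicity in time of solutions of the KdV equation}, Duke Math. J. 167 (2018).

\bibitem{BKPSV} B. Birnir, C. Kenig, G. Ponce, N. Svanstedt and L. Vega, \emph{On the ill-posedness of the IVP for the generalized Korteweg--de Vries and nonlinear Schr\"odinger equations}, J. London Math. Soc. 53 (1996).

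\bibitem{BonaSmith} J. Bona and R. Smith, \emph{The initial-value problem for the Korteweg--de Vries equation}, Philos. Trans. Roy. Soc. London Ser. A 278 (1975).

\bibitem{Bourgain} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. II}, Geom. Funct. Anal. 3 (1993).

\bibitem{CKV} A. Chapouto, R. Killip and M. Vi\c san, \emph{Bounded solutions of KdV: uniqueness and the loss of almost periodicity}, Duke Math. J. 173 (2024).

\bibitem{DG} D. Damanik and M. Goldstein, \emph{On the existence and uniqueness of global solutions for the KdV equation with quasi-periodic initial data}, J. Amer. Math. Soc. 29 (2016).

\bibitem{Gubinelli} M. Gubinelli, \emph{Rough solutions for the periodic Korteweg--de Vries equation}, Commun. Pure Appl. Anal. 11 (2012).

\bibitem{KV} R. Killip and M. Vi\c san, \emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. 190 (2019).

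\bibitem{KVZ} R. Killip, M. Vi\c san and X. Zhang, \emph{Low regularity conservation laws for integrable PDE}, Geom. Funct. Anal. 28 (2018).

\bibitem{Klaus} F. Klaus, \emph{Global well-posedness of defocusing cubic NLS in $M^{\infty,1}(\R)$}, arXiv:2609.29147.

\bibitem{KochTataru} H. Koch and D. Tataru, \emph{Conserved energies for the cubic nonlinear Schr\"odinger equation in one dimension}, Duke Math. J. 167 (2018).

\bibitem{KochTzvetkov} H. Koch and N. Tzvetkov, \emph{Nonlinear wave interactions for the Benjamin--Ono equation}, Int. Math. Res. Not. (2005).

\bibitem{Kotani} S. Kotani, \emph{Construction of KdV flow: a unified approach}, arXiv:2107.05428.

\bibitem{KWXZ} S. Kotani, Y. Wang, J. Xu and S. Zhang, \emph{Global flows for the cubic nonlinear Schr\"odinger equation without decay assumptions}, arXiv:2609.23324.

\bibitem{MGK} R. Miura, C. Gardner and M. Kruskal, \emph{Korteweg--de Vries equation and generalizations. II. Existence of conservation laws and constants of motion}, J. Math. Phys. 9 (1968).

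\bibitem{Schippa} R. Schippa, \emph{Low-regularity well-posedness for dispersive equations with derivative nonlinearity and quasi-periodic initial data}, arXiv:2608.09470.

\bibitem{TT} H. Takaoka and Y. Tsutsumi, \emph{Well-posedness of the Cauchy problem for the modified KdV equation with periodic boundary condition}, Int. Math. Res. Not. (2004).

\bibitem{Tsugawa} K. Tsugawa, \emph{Local well-posedness of the KdV equation with quasi-periodic initial data}, SIAM J. Math. Anal. 44 (2012).

\end{thebibliography}

\end{document}
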